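\documentclass[reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,mathrsfs,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fB}{\mathfrak B}
\newcommand{\one}{\mathbf 1}
\newcommand{\dv}{\operatorname{div}}
\allowdisplaybreaks

\begin{document}

\title[Large deviations in the incompressible limit]
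{From Fluctuating Kinetic Theory to Fluctuating Hydrodynamics:
Large Deviations of a Boltzmann Gas in the Incompressible Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the nonlinear Landau--Lifshitz theory of an incompressible fluid,
at the level of path large deviations, from a gas with Poissonian hard-sphere
collisions. The $N$ particles move freely on the torus and collide within
spatial cells. The cell size and the Knudsen number $\kappa$ vanish as
$N\to\infty$, and both may be powers of $N$. We show that the large deviations
of the velocity and temperature fields have speed $N\kappa^2$ and are governed
by the action of the fluctuating Navier--Stokes--Fourier system, with the
transport coefficients of the Boltzmann equation. In dimension two we prove a
full large-deviation principle. In dimension three we prove the upper bound on
all paths and the matching lower bound on all paths whose velocity lies in
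$L^4_{t,x}$. The time horizon and the $L^2$ initial profile are arbitrary. In
particular, the gas concentrates exponentially fast on Leray solutions.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A dilute gas has two stochastic descriptions above the scale of its particles.
At the kinetic scale, the randomness of collisions adds a Poisson noise to the
Boltzmann equation, and the cost of an atypical evolution is a relative entropy
between collision rates \cite{Rez98,Bou20,BGSS23}. At the fluid scale, the
theory of Landau and Lifshitz \cite{LL87} adds Gaussian stresses and heat fluxes
to the Navier--Stokes--Fourier system, and the cost is quadratic. The second
description is expected to follow from the first at small Knudsen number. For
the linearized equations this expectation goes back to \cite{BZ69}.

The nonlinear problem is the long-term goal of Wu's program of fluctuating
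kinetic theory \cite{Wu26a,Wu26b}. In \cite{Wu26a}, the Poissonian Boltzmann
equation is given a meaning as a coarse-grained jump process, and a path
large-deviation principle is proved at fixed mesh and fixed Knudsen number. In
\cite{Wu26b}, the Hamiltonian of the Poissonian equation, evaluated at a smooth
local Maxwellian and a corrected test function, is shown to converge to the
Landau--Lifshitz Hamiltonian. This identifies the scaling. It does not estimate
the probability of a fluid path, because the kinetic states that produce a rare
event need not be smooth or chaotic.

In this paper we prove such estimates for a particle system, in a single limit
and globally in time. The argument has three steps.
\begin{enumerate}[label=\textbf{Step \arabic*.},leftmargin=*]
\item \emph{Hydrodynamic limit of the collision action.} Kinetic paths with
bounded rescaled entropy and collision cost converge, along subsequences, to
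solutions of a controlled Navier--Stokes--Fourier system. No regularity is
assumed.
\item \emph{Molecular chaos on rare events.} Every event of probability at
least $e^{-CN\kappa^2}$ carries a law of almost minimal entropy under which
colliding particles are almost independent. Together with Step~1, this gives
the upper bound.
\item \emph{Realization of fluid paths.} We tilt the collision rates and use
the first two steps, together with time reversal, to identify the limit of the
tilted gas. This gives the lower bound.
\end{enumerate}

\subsection{The Landau--Lifshitz action}

We consider $N$ particles on $\T^d$, $d\in\{2,3\}$, with mean free path of
order $\kappa$. They collide at random within cells of side $h\ll\kappa$. We
observe velocity and temperature fluctuations of size $\kappa$ on the diffusive
time scale, and we put $a_N=N\kappa^2$. Fluctuating hydrodynamics predicts
\begin{equation}\label{LL}
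\begin{aligned}
 \partial_tu+\dv(u\otimes u)+\nabla p
 &=\nu\Delta_xu+\sqrt{2\nu/a_N}\,\dv\dot{\mathcal W}_1,\qquad \dv u=0,\\
 c_p\bigl(\partial_t\theta+\dv(\theta u)\bigr)
 &=\lambda\Delta_x\theta+\sqrt{2\lambda/a_N}\,\dv\dot{\mathcal W}_2,
\end{aligned}
\end{equation}
where $c_p=(d+2)/2$ and $\dot{\mathcal W}_1,\dot{\mathcal W}_2$ are independent
space--time white noises. System \eqref{LL} is formal, but its
Freidlin--Wentzell action is well defined. With $\mathbf P$ denoting the Leray
projection, it is
\begin{equation}\label{action}
 \frac1{4\nu}\int_0^T
 \|\partial_tu+\mathbf P\dv(u\otimes u)-\nu\Delta_xu\|_{\dot H^{-1}}^2\,dt
 +\frac1{4\lambda}\int_0^T
 \|c_p(\partial_t\theta+\dv(\theta u))-\lambda\Delta_x\theta\|_{\dot H^{-1}}^2\,dt.
\end{equation}
Theorem~\ref{thm:main} states that \eqref{action} is the dynamical rate
function of the gas on all paths when $d=2$, and on all paths with
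$u\in L^4_{t,x}$ when $d=3$. On the remaining three-dimensional paths it gives
an upper bound, with an additional charge for any violation of the energy
inequality.

\subsection{Difficulties and main ideas}

An event at speed $a_N$ changes the collision rates by a relative amount of
order $\kappa^2$. The Stosszahlansatz must therefore hold to precision
$o(\kappa^2)$ on an arbitrary rare event. At the same time, such an event may
contain dense clusters and very fast particles. Its entropy gives no uniform
bound on the rescaled number of collisions or on the heat flux. The kinetic
equation must then be renormalized, and this cannot be done directly on an
empirical measure.

We handle both problems by choosing a suitable law on the event. Among the laws
that it supports, we take one that almost minimizes the path entropy minus a
small multiple of the one-particle entropies. Lemma~\ref{lem:decoupling} shows
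that under this law the particles are almost pairwise independent, in the
strong sense of mutual information. The mean density and the mean collision
flux then form a deterministic kinetic path, and this path can be renormalized.

For the deterministic step we extend the Navier--Stokes limit of Golse and
Saint-Raymond \cite{GSR04,GSR09} to paths of bounded action with delocalized
collisions. We follow their use of the fluctuation $(\sqrt G-1)/\kappa$, their
relaxation estimate, and their treatment of conservation defects. The central
point is the uniform integrability of the square of this fluctuation. We obtain
it from $L^2$ velocity averaging \cite{GLPS88}, applied to a truncation of
$|G-1|/\kappa$, in place of averaging in $L^1$. Acoustic waves are removed by
the argument of Lions and Masmoudi \cite{LM01}.

\subsection{Related literature}

\noindent\emph{Large deviations for incompressible fluids.}
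The closest result is that of Quastel and Yau \cite{QY98}. Following
\cite{EMY96}, they derived weak solutions of the Navier--Stokes equations, and
large-deviation bounds with an $H^{-1}$ action, from three-dimensional lattice
gases with finitely many velocities. Gess, Heydecker and Wu \cite{GHW23}
obtained the same action from a regularization of the first equation in
\eqref{LL}. From their work we take the use of weak--strong uniqueness in the
lower bound, the class $L^4_{t,x}$, and the link between time reversal and the
energy inequality. In our model the velocities are continuous, transport is
deterministic, and all randomness in the dynamics comes from elastic
collisions. A formal passage from kinetic to fluid large deviations is studied
in \cite{Fel23}. We know of no earlier proof of it for a Boltzmann gas.

\medskip
\noindent\emph{Hydrodynamic limits.}
The derivation of Leray solutions from the deterministic Boltzmann equation was
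initiated in \cite{BGL93} and completed in \cite{LM01,GSR04,GSR09,LM10}. For
Newtonian hard spheres, \cite{DHM25} derives smooth solutions of the fluid
equations, and \cite{BGSS24} derives linear fluctuating hydrodynamics at
equilibrium. These two works treat a harder microscopic dynamics than ours, and
they concern typical behavior.

\medskip
\noindent\emph{Kinetic large deviations.}
At fixed Knudsen number, large-deviation bounds were proved for homogeneous
models in \cite{Leo95,Hey23,BBBC22}, for a one-dimensional discrete-velocity
gas in \cite{Rez98}, and for hard spheres over short times in \cite{BGSS23}. We
use the density--flux formulation of the homogeneous theory, and the pair of
forward and backward costs that appears in \cite{BBO26}. Our proof does not
need a large-deviation principle at the kinetic level.

\medskip
\noindent\emph{Decoupling by conditioning.}
Lemma~\ref{lem:decoupling} is a relative of the pinning lemma
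\cite{Mon08,RT12}; see also \cite{Eld18,Aus20}, and \cite{BV24} for a version
controlled by mutual information. The penalized form used here works on a
continuous state space and at many times at once, and it keeps the path entropy
under control.

\subsection{Structure of the paper}
Section~\ref{sec:setup} defines the model and states the results.
Section~\ref{sec:rate} collects the properties of the rate function.
Sections~\ref{sec:hydro}, \ref{sec:upper} and \ref{sec:lower} carry out
Steps~1, 2 and 3. Appendix~\ref{app} contains a coercivity estimate.

\section{Setup of the particle model and main results}\label{sec:setup}

Fix $d\in\{2,3\}$ and $T>0$, and let $\T^d=\R^d/\mathbb Z^d$. We write
\[
 M(v)=(2\pi)^{-d/2}e^{-|v|^2/2},\qquad dm=M\,dx\,dv,\qquad
 \langle\varphi\rangle=\int\varphi M\,dv,\qquad \ell(y)=y\log y-y+1.
\]
Relative entropy is denoted by $H(\cdot|\cdot)$. Constants $C$ are independent
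of $N$, $\kappa$ and $h$.

\subsection{Definition of the model}

Let $h^{-1}\in\mathbb N$ and divide $\T^d$ into cubic cells of side $h$. Put
$\chi_h(x,x_*)=h^{-d}$ if $x$ and $x_*$ lie in the same cell, and
$\chi_h(x,x_*)=0$ otherwise. A collision mark is a point
$c=(x,x_*,v,v_*,\omega)$ with $\omega\in\mathbb S^{d-1}$. We set
\[
 v'=v-((v-v_*)\cdot\omega)\omega,\qquad
 v_*'=v_*+((v-v_*)\cdot\omega)\omega,\qquad b=|(v-v_*)\cdot\omega|.
\]
For $\varphi=\varphi(x,v)$ we write $\varphi_*=\varphi(x_*,v_*)$,
$\varphi'=\varphi(x,v')$, $\varphi_*'=\varphi(x_*,v_*')$ and
$\Delta\varphi=\varphi'+\varphi_*'-\varphi-\varphi_*$. With $d\omega$ the
uniform probability measure, let
\[
 d\mu=bMM_*\,dv\,dv_*\,d\omega,\qquad d\mu_h=\chi_h\,dx\,dx_*\,d\mu.
\]
For a function $F$ of the mark, put $\widetilde F(c)=F(x,x_*,v',v_*',\omega)$.
We call $F$ \emph{symmetric} if it is invariant under
$(x,v)\leftrightarrow(x_*,v_*)$. Both transformations preserve $\mu_h$.

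The gas consists of particles $z_i=(x_i,v_i)$, $1\le i\le N$. Between
collisions, $\dot x_i=v_i/\kappa$ and $\dot v_i=0$. Each pair $i<j$ undergoes
the collision $(v_i,v_j)\mapsto(v_i',v_j')$ with parameter $\omega$ at rate
\begin{equation}\label{rate}
 \frac1{N\kappa^2}\,\chi_h(x_i,x_j)\,|(v_i-v_j)\cdot\omega|\,d\omega.
\end{equation}
This is the Markov process underlying Bird's simulation method
\cite{Bir94,Wag92}. It conserves momentum and energy, so it does not explode,
and it leaves $m^{\otimes N}$ invariant. We denote its stationary law on
$[0,T]$ by $\PP_N$. The parameters $\omega$ are recorded as part of the
trajectory.

For symmetric $F=F(t,c)$, let $\cN(F)$ be the sum of $F$ over all collisions in
$[0,T]$, evaluated at the incoming states. Its compensator is
\[
 \cN^0(F)=\frac1{2N\kappa^2}\sum_{i\ne j}\int_0^T\!\!\int
 (\chi_h\,b\,F)(t,x_i,x_j,v_i,v_j,\omega)\,d\omega\,dt.
\]
The empirical measure $\pi_t^N=N^{-1}\sum_i\delta_{z_i(t)}$ satisfies
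\[
 \pi^N_t(\varphi)-\pi^N_0(\varphi)
 =\frac1\kappa\int_0^t\pi^N_{t'}(v\cdot\nabla_x\varphi)\,dt'
 +\frac1N\,\cN(\one_{[0,t]}\Delta\varphi).
\]
This is the Poissonian Boltzmann equation of \cite{Wu26a} with mass quantum
$1/N$, in the diffusive scaling and with collisions coarse-grained over spatial
cells. Unlike \cite{Wu26a}, we discretize neither the velocities nor the
transport, so that the conservation laws are exact.

We assume throughout that $\kappa=\kappa_N$ and $h=h_N$ satisfy
\begin{equation}\label{scaling}
 \kappa\to0,\qquad h/\kappa\to0,\qquad N\kappa^{16}h^{5d}\to\infty.
\end{equation}
For example, any $\kappa=N^{-\alpha}$ with $0<\alpha<1/(16+5d)$ is allowed,
with a suitable $h$.

\subsection{Hydrodynamic fields and the rate function}

The linearized collision operator is
$\cL\varphi=-\int\Delta\varphi\,bM_*\,dv_*\,d\omega$. We use the following
classical facts \cite{CIP94,LM10}. The operator $\cL$ is self-adjoint and
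nonnegative on $L^2(M)$, with domain $L^2((1+|v|)^2M)$. Its kernel is spanned
by $1,v_1,\dots,v_d,|v|^2$, and its range is $(\ker\cL)^\perp$. Moreover,
$\int\Delta\varphi\,\Delta\psi\,d\mu=4\langle\varphi\,\cL\psi\rangle$.

Let $\Pi$ be the orthogonal projection onto $\ker\cL$, and put
\[
 \xi=\frac{|v|^2-(d+2)}2,\qquad A=v\otimes v-\frac{|v|^2}d\,\mathrm{Id},\qquad
 B=v\,\xi .
\]
Every component $E$ of $A$ or $B$ is orthogonal to $\ker\cL$. Let
$\widehat E\perp\ker\cL$ solve $\cL\widehat E=E$. By isotropy,
\begin{equation}\label{iso}
 \langle\widehat A_{ij}A_{kl}\rangle
 =\nu\Bigl(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}
 -\frac2d\delta_{ij}\delta_{kl}\Bigr),\qquad
 \langle\widehat B_iB_j\rangle=\lambda\delta_{ij},\qquad
 \langle\widehat A_{ij}B_k\rangle=0 .
\end{equation}
This defines the viscosity $\nu>0$ and the heat conductivity $\lambda>0$.

Let $\cH$ be the space of pairs $U=(u,\theta)\in L^2(\T^d;\R^d\times\R)$ with
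$\dv u=0$ and $\int\theta\,dx=0$. Thus the temperature is measured from its
spatial mean. For $W=(w,\zeta)$ we set
\[
 (U,W)=\int(u\cdot w+c_p\theta\zeta)\,dx,\qquad g_W=w(x)\cdot v+\zeta(x)\xi(v).
\]
The norm of $\cH$ is $\|W\|=\|g_W\|_{L^2(m)}$. Let $\cH^s=\cH\cap H^s$, with
dual $\cH^{-s}$, and note that $\cH^3\subset C^1$. The \emph{hydrodynamic
field} of the gas is defined by
\[
 (U^N_t,W)=\frac1{N\kappa}\sum_{i=1}^Ng_W(z_i(t)),\qquad W\in\cH^3.
\]
It is a random element of $\mathscr X=D([0,T];\cH^{-3})$, which carries the
Skorokhod $J_1$ topology. We write $\|U\|_\infty=\sup_t\|U_t\|_{\cH^{-3}}$.

Define
\[
 \fD(U,W)=\int(\nu\nabla u:\nabla w+\lambda\nabla\theta\cdot\nabla\zeta)\,dx,
 \qquad \fD(U)=\fD(U,U),\qquad \fB(U,W)=(U,u\cdot\nabla W).
\]
Let $\Lambda W=\nabla w(x):\Delta\widehat A+\nabla\zeta(x)\cdot\Delta\widehat B$,
a function of $(x,v,v_*,\omega)$. By \eqref{iso},
\begin{equation}\label{FD}
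 \int\Lambda U\,\Lambda W\,dx\,d\mu=4\,\fD(U,W),\qquad U,W\in\cH^1.
\end{equation}

\begin{definition}[Controlled path]
A path $U\in C([0,T];\cH^{-3})\cap L^\infty(0,T;\cH)\cap L^2(0,T;\cH^1)$ is
controlled if there is $V\in L^2(0,T;\cH^1)$ such that, for all $W\in\cH^3$ and
$t\le T$,
\begin{equation}\label{skeleton}
 (U_t,W)-(U_0,W)=\int_0^t\bigl[\fB(U,W)-\fD(U,W)+2\fD(V,W)\bigr]\,dt'.
\end{equation}
We normalize the control $V$ to have zero spatial mean, which makes it unique.
\end{definition}

For a controlled path, $\int_0^T\fD(V)\,dt$ equals the action \eqref{action}.
The excess in its energy balance is
\[
 \cE_t(U)=\tfrac12\|U_t\|^2-\tfrac12\|U_0\|^2
 +\int_0^t\bigl[\fD(U)-2\fD(V,U)\bigr]\,dt'.
\]
For $U^{\rm in}\in\cH$, define
\begin{equation}\label{ratefn}
 \cI^{U^{\rm in}}(U)=\tfrac12\|U_0-U^{\rm in}\|^2+\int_0^T\fD(V)\,dt
 +\sup_{t\le T}\cE_t(U)
\end{equation}
on controlled paths, and $\cI^{U^{\rm in}}=+\infty$ elsewhere. The last term is
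nonnegative because $\cE_0=0$. Let $\mathscr X_4$ be the set of controlled
paths with $u\in L^4((0,T)\times\T^d)$.

\subsection{Main results}

Let $U^{\rm in}\in\cH$. Choose $U_N^{\rm in}\in\cH\cap L^\infty$ with
$U_N^{\rm in}\to U^{\rm in}$ in $\cH$ and
$\kappa\|U_N^{\rm in}\|_{L^\infty}\to0$. Let $\PP_N^{\rm in}$ be the law of the
gas whose particles are initially independent, with local Maxwellian law
proportional to $\exp(\kappa g_{U_N^{\rm in}})\,dm$.

\begin{theorem}[Large deviations in the incompressible limit]\label{thm:main}
Assume \eqref{scaling} and let $a_N=N\kappa^2$. The functional
$\cI^{U^{\rm in}}$ has compact sublevel sets in $\mathscr X$, and the last term
in \eqref{ratefn} vanishes on $\mathscr X_4$. For every closed set
$\mathcal F$ and every open set $\mathcal O$ in $\mathscr X$,
\begin{align}
 \limsup_{N\to\infty}a_N^{-1}\log\PP_N^{\rm in}(U^N\in\mathcal F)
 &\le-\inf_{\mathcal F}\cI^{U^{\rm in}},\label{UB}\\
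 \liminf_{N\to\infty}a_N^{-1}\log\PP_N^{\rm in}(U^N\in\mathcal O)
 &\ge-\inf_{\mathcal O\cap\mathscr X_4}\cI^{U^{\rm in}}.\label{LB}
\end{align}
If $d=2$, every controlled path belongs to $\mathscr X_4$, so that $U^N$
satisfies a full large-deviation principle.
\end{theorem}

We call $U$ a \emph{Leray solution} if it is controlled with $V=0$ and
$\|u_t\|_{L^2}^2+2\nu\int_0^t\|\nabla u\|_{L^2}^2\le\|u_0\|_{L^2}^2$ for all
$t$.

\begin{corollary}[Concentration on Leray solutions]\label{cor:leray}
Let $\mathcal O\subset\mathscr X$ be an open set containing all Leray solutions
with initial value $U^{\rm in}$. Then there is $c_0>0$ such that
$\PP^{\rm in}_N(U^N\notin\mathcal O)\le e^{-c_0N\kappa^2}$ for all large $N$.
\end{corollary}

\begin{remark}
When $d=3$ we do not prove the lower bound on all paths. The class
$L^4_{t,x}$ is the one obtained in \cite{GHW23} for the regularized stochastic
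Navier--Stokes equation itself. Condition \eqref{scaling} requires many
particles per cell, and its exponents are not optimized.
\end{remark}

\section{Analysis of the rate function}\label{sec:rate}

This section proves that the rate function is good, that smooth paths are dense
in $\mathscr X_4$ together with their cost, and that smooth paths are stable.
We write $\cI=\cI^0$. Expanding $\fD(U-V)$ gives
\begin{equation}\label{twosided}
 \cI(U)=\sup_{t\le T}\Bigl\{\tfrac12\|U_t\|^2+\int_0^t\fD(U-V)\,dt'
 +\int_t^T\fD(V)\,dt'\Bigr\}.
\end{equation}
Smooth controlled paths satisfy $\cE_t=0$, since $\fB(U,U)=0$.

\begin{lemma}\label{lem:good}
The sublevel sets of $\cI^{U^{\rm in}}$ are compact in $C([0,T];\cH^{-3})$.
\end{lemma}

\begin{proof}
Let $\cI(U^n)\le a$. By \eqref{twosided}, $U^n$ is bounded in
$L^\infty\cH\cap L^2\cH^1$ and $V^n$ is bounded in $L^2\cH^1$. By
\eqref{skeleton}, $U^n$ is equicontinuous in $\cH^{-3}$. Along a subsequence,
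$U^n\to U$ in $C([0,T];\cH^{-3})$, hence in $L^2\cH$ by interpolation, and
$V^n\rightharpoonup V$. We can pass to the limit in \eqref{skeleton}, and each
expression in braces in \eqref{twosided} is weakly lower semicontinuous. Thus
$\cI(U)\le a$. For general $U^{\rm in}$,
\[
 \cI^{U^{\rm in}}(U)=\cI(U)-(U^{\rm in},U_0)+\tfrac12\|U^{\rm in}\|^2
 \ge\tfrac12\cI(U)-\tfrac12\|U^{\rm in}\|^2,
\]
and the linear term is continuous on the sublevel sets of $\cI$.
\end{proof}

\begin{lemma}\label{lem:theta}
Let $u,F\in L^2((0,T)\times\T^d;\R^d)$ with $\dv u=0$. Let
$\theta\in L^\infty L^2\cap L^2H^1$ be a weakly continuous solution of
$c_p(\partial_t\theta+\dv(\theta u))=\lambda\Delta_x\theta-\dv F$. Then, for
all $t$,
\[
 \frac{c_p}2\|\theta_t\|_{L^2}^2+\lambda\int_0^t\|\nabla\theta\|_{L^2}^2
 =\frac{c_p}2\|\theta_0\|_{L^2}^2+\int_0^t\!\!\int F\cdot\nabla\theta.
\]
In particular, $\theta$ is determined by $u$, $F$ and $\theta_0$.
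\end{lemma}

\begin{proof}
Let $\mathsf F_n$ denote convolution in $x$ with the Fej\'er kernel, and let
$T_k(y)=\max(-k,\min(y,k))$. Apply $\mathsf F_n$ to the equation and multiply
by $T_k(\mathsf F_n\theta)$. Since $\dv(\theta u)=u\cdot\nabla\theta\in L^1$,
the transport term converges to $c_p\iint T_k(\theta)\,u\cdot\nabla\theta$ as
$n\to\infty$. This vanishes, because $T_k(\theta)\nabla\theta$ is the gradient
of a function in $L^2H^1$. The other terms converge because
$\mathsf F_n\theta\to\theta$ in $L^2H^1$, and in $L^2$ at each time. Now let
$k\to\infty$.
\end{proof}

\begin{lemma}\label{lem:dense}
Let $U\in\mathscr X_4$. Then $\sup_t\cE_t(U)=0$, and there are controlled paths
$U^n\in C^\infty([0,T]\times\T^d)$ with $\|U^n-U\|_\infty\to0$ and
$\cI(U^n)\to\cI(U)$. If $d=2$, every controlled path belongs to $\mathscr X_4$.
\end{lemma}

\begin{proof}
Write $V=(V_u,V_\theta)$. The velocity $\mathsf F_nu$ solves the velocity part
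of \eqref{skeleton} with a control whose distance from $\mathsf F_nV_u$ in
$L^2H^1$ is at most
$C\|\mathsf F_n(u\otimes u)-\mathsf F_nu\otimes\mathsf F_nu\|_{L^2_{t,x}}$. This
tends to zero since $u\in L^4$. Moreover, $\mathsf F_nu$ is an $H^1$ function
of time with values in a finite-dimensional space, and its spatial mean is
constant. Smoothing it in time, we obtain smooth velocities $u^n\to u$ in $L^4$
and in $C([0,T];H^{-3})$, such that $u^n_0\to u_0$ in $L^2$ and the controls
converge to $V_u$ in $L^2H^1$.

Let $\theta^n$ solve the linear temperature equation with velocity $u^n$ and
with smooth mean-zero data converging to $\theta_0$ in $L^2$ and to $V_\theta$
in $L^2H^1$. The energy identity and the compactness argument of
Lemma~\ref{lem:good} show that $\theta^n$ is relatively compact in
$C([0,T];H^{-3})$. By Lemma~\ref{lem:theta}, its only limit point is $\theta$.
Therefore $U^n=(u^n,\theta^n)\to U$, and
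\[
 \cI(U)\le\lim_n\cI(U^n)=\tfrac12\|U_0\|^2+\int_0^T\fD(V)\,dt\le\cI(U).
\]
The last assertion is Ladyzhenskaya's inequality.
\end{proof}

\begin{lemma}\label{lem:stable}
Let $U$ and $\bar U$ be controlled paths with controls $V$ and $\bar V$.
Suppose that $\bar U$ is smooth and $U_0=\bar U_0$. Then
\[
 \sup_t\|U_t-\bar U_t\|^2\le C_{\bar U}
 \Bigl(\int_0^T\fD(V-\bar V)\,dt+\sup_t\cE_t(U)\Bigr).
\]
\end{lemma}

\begin{proof}
Put $W=U-\bar U$. Since $u$ and $\bar u$ are divergence free,
$\fB(U,\bar U)+\fB(\bar U,U)=\fB(W,\bar U)$. Testing the equation for each path
with the other path, and using the definition of $\cE_t$, gives
\[
 \tfrac12\|W_t\|^2=\cE_t(U)+\int_0^t
 \bigl[-\fD(W)+2\fD(V-\bar V,W)-\fB(W,\bar U)\bigr]\,dt'.
\]
The integrand is at most $\fD(V-\bar V)+C\|\nabla\bar U\|_{L^\infty}\|W\|^2$.
Gronwall's lemma finishes the proof.
\end{proof}

\section{The hydrodynamic limit of controlled kinetic paths}\label{sec:hydro}

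This section is deterministic. We first prove compactness of the fluctuations,
then derive approximate conservation laws and compute their fluxes, and finally
pass to the limit. The parameters run through a sequence with $\kappa\to0$ and
$h/\kappa\to0$, whose index we omit.

\begin{definition}[Kinetic path]
A kinetic path consists of nonnegative functions $G\in C([0,T];L^1(m))$ and
$J\in L^1(dt\,d\mu_h)$, with $J$ symmetric, such that
\begin{equation}\label{balance}
 (\kappa\partial_t+v\cdot\nabla_x)G
 =\frac1\kappa\int(\widetilde J-J)\,\chi_hbM_*\,dx_*\,dv_*\,d\omega
\end{equation}
holds in integrated form along almost every characteristic. Its forward and
backward controls are
\[
 r^+=\kappa^{-2}\bigl(\sqrt J-\sqrt{GG_*}\bigr),\qquad
 r^-=\kappa^{-2}\bigl(\sqrt J-\sqrt{G'G_*'}\bigr).
\]
\end{definition}

We write $\|\cdot\|_h$ for the norm of $L^2(dt\,d\mu_h)$. For a function $F$ of
$(t,c)$, the norm of $\int\chi_hF\,dx_*$ in $\mathbb L=L^2(dt\,dx\,d\mu)$ is at
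most $\|F\|_h$. We write $F\rightharpoonup F_\infty$ if $\|F\|_h$ is bounded
and these averages converge weakly to $F_\infty$ in $\mathbb L$. In that case
$\widetilde F\rightharpoonup\widetilde F_\infty$. If $F$ is symmetric, testing
with continuous functions shows that $F_\infty$ is symmetric in $(v,v_*)$.

\begin{theorem}\label{thm:hydro}
Let $(G,J)$ be a sequence of kinetic paths such that
\begin{equation}\label{hyp}
 \sup_t\int\ell(G_t)\,dm\le C\kappa^2,\qquad \|r^+\|_h+\|r^-\|_h\le C.
\end{equation}
Define $(U^G_t,W)=\kappa^{-1}\int G_t\,g_W\,dm$. Along a subsequence,
$r^\pm\rightharpoonup r^\pm_\infty$ and $\|U^G-U\|_\infty\to0$ for a controlled
path $U$. Its control $V$ satisfies, for almost every $t$ and all $W\in\cH^1$,
\begin{equation}\label{controls}
 2\fD(V,W)=\int r^+_\infty\,\Lambda W\,dx\,d\mu,\qquad
 2\fD(U-V,W)=\int r^-_\infty\,\Lambda W\,dx\,d\mu.
\end{equation}
Moreover, $\frac12\|U_t\|^2\le\liminf\kappa^{-2}\int\ell(G_t)\,dm$ for every
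$t$.
\end{theorem}

For the rest of the section we assume \eqref{hyp}, and we pass to a subsequence
along which $r^\pm\rightharpoonup r^\pm_\infty$. Put
$\phi=(\sqrt G-1)/\kappa$ and
\begin{gather}
 q=r^+-r^-=\kappa^{-1}\Delta\phi+\phi'\phi_*'-\phi\phi_*,\label{q}\\
 s=\kappa^{-2}\bigl(\widetilde J^{1/2}-J^{1/2}\bigr)=\widetilde{r^-}-r^+,\qquad
 S=\widetilde J^{1/2}+J^{1/2}=2\sqrt{GG_*}+\kappa^2\mathsf e,\label{sS}
\end{gather}
where $\mathsf e=2r^++s$. The functions $q$, $s$ and $\mathsf e$ are symmetric
and bounded in $\|\cdot\|_h$. Also $\widetilde s=-s$ and $\widetilde S=S$. If
$\beta$ is Lipschitz and piecewise $C^1$, the chain rule along characteristics
gives
\begin{equation}\label{renorm}
 (\kappa\partial_t+v\cdot\nabla_x)\frac{\beta(G)}\kappa
 =\beta'(G)\int sS\,\chi_hbM_*\,dx_*\,dv_*\,d\omega.
\end{equation}
We have $\ell(y)\ge(\sqrt y-1)^2$ and $\ell(y)\ge y(\log y-1)$. Hence,
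uniformly in $t$ and in $k\ge8$,
\begin{equation}\label{tails}
 \|\phi_t\|_{L^2(m)}\le C,\qquad
 \log k\int_{\{G>k\}}G\,dm
 +\int_{\{G>ke^{|v|^2/8}\}}G\,(\log k+|v|^2)\,dm\le C\kappa^2.
\end{equation}

\subsection{Compactness}

Let $P_n$ be the projection onto spatial frequencies of modulus at most $n$. We
call a sequence $F$ \emph{compact in $x$} if it is bounded in $L^\infty_tL^2_x$
and
\[
 \lim_{n\to\infty}\limsup_{\kappa\to0}\|F-P_nF\|_{L^2_{t,x}}=0 .
\]
Then $|F|^2$ is uniformly integrable, because $P_nF$ is bounded in
$L^\infty_{t,x}$ for each $n$.

\begin{lemma}\label{lem:averaging}
Let $\beta$ be Lipschitz, piecewise $C^1$ and constant near infinity, with
$\beta(1)=0$. For every $\eta\in L^2(M)$, the sequence
$\kappa^{-1}\langle\eta\,\beta(G)\rangle$ is compact in $x$.
\end{lemma}

\begin{proof}
Put $\psi=\beta(G)/\kappa$, so that $|\psi|\le C\min(|\phi|,\kappa^{-1})$. By
density we may assume that $\eta$ is bounded and supported in $\{|v|\le R\}$.
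Let $G^\sharp=G\one_{\{G>8e^{|v|^2/8}\}}$. Since $(1+\sqrt G)|\beta'(G)|\le C$,
the right-hand side of \eqref{renorm} is bounded in modulus by $f_2+f_1$, where
\[
 f_2=C\!\int|s|\,e^{|v_*|^2/16}\chi_hbM_*\,dx_*dv_*d\omega,\qquad
 f_1=C\!\int|s|\bigl((G^\sharp_*)^{1/2}+\kappa^2|\mathsf e|\bigr)
 \chi_hbM_*\,dx_*dv_*d\omega .
\]
By the Cauchy--Schwarz inequality and \eqref{tails},
$\|f_2\one_{\{|v|\le R\}}\|_{L^2(dt\,dm)}\le C_R$ and
$\|f_1\|_{L^1(dt\,dm)}\le C\kappa$.

Extend all functions by zero outside $[0,T]$, and write
$f^\sigma(t,x,v)=f(t-\kappa\sigma,x-\sigma v,v)$ for $0<\sigma\le1$. For
$t\in[\kappa\sigma,T]$, integration along characteristics and the bound
$|\psi|\le C/\kappa$ give
\[
 |\psi-\psi^\sigma|^2\le2\Bigl(\int_0^\sigma f_2^{\sigma'}d\sigma'\Bigr)^2
 +\frac C\kappa\int_0^\sigma f_1^{\sigma'}d\sigma' .
\]
The two remaining time intervals have length $\kappa\sigma$, and $\psi$ is
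bounded in $L^\infty_tL^2(m)$. Hence
$\|(\psi-\psi^\sigma)\one_{\{|v|\le R\}}\|^2_{L^2(dt\,dm)}\le C_R\sigma$.

The map $\psi\mapsto\sigma^{-1}\int_0^\sigma\psi^{\sigma'}d\sigma'$ is a Fourier
multiplier in $(t,x)$. At frequency $(\tau,\mathbf n)$, its symbol is bounded
by $\min\{1,C(\sigma|\kappa\tau+\mathbf n\cdot v|)^{-1}\}$. The Gaussian
average in $v$ of the square of this bound is at most $C/(\sigma|\mathbf n|)$.
Plancherel's theorem and the Cauchy--Schwarz inequality in $v$ now give
\[
 \|(1-P_n)\langle\eta\psi\rangle\|_{L^2_{t,x}}^2
 \le C_\eta\Bigl(\sigma+\frac1{\sigma n}\Bigr).
\]
Take $\sigma=n^{-1/2}$.
\end{proof}

Let $\mathsf E_h$ denote the average over spatial cells, and put
$\phi^\perp=\phi-\Pi\phi$. Define functions of $(t,x)$ by
\[
 X=\|\phi\|_{L^2(M)},\qquad Y=\mathsf E_hX,\qquad
 Q=\int\chi_h\|q\|_{L^2(\mu)}\,dx_*,\qquad \Xi=Q+X^2+Y^2.
\]
The sequences $X$, $Y$ and $Q$ are bounded in $L^2_{t,x}$. By \eqref{q}, the
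norm of $\Delta\phi$ in $L^2(\min(b,1)MM_*\,dv\,dv_*\,d\omega)$ is at most
$\kappa\|q\|_{L^2(\mu)}+2\kappa X(t,x)X(t,x_*)$. Apply Lemma~\ref{lem:coercive}
to $\phi(t,x,\cdot)$ and $\phi(t,x_*,\cdot)$, and average over $x_*$. This
gives the relaxation estimate
\begin{equation}\label{relax}
 \|\phi^\perp\|_{L^2(M)}\le C\kappa(Q+XY)\le C\kappa\,\Xi.
\end{equation}

\begin{lemma}\label{lem:UI}
The sequence $\Xi$ is uniformly integrable on $[0,T]\times\T^d$. Moreover,
$\phi^\perp\to0$ in $L^2(dt\,dm)$, and $\phi^2$ is uniformly integrable for
$dt\,dm$.
\end{lemma}

\begin{proof}
Fix $k\ge8$ and put
\[
 Z_k=\kappa^{-1}\langle\min(|G-1|,k)\rangle,\qquad
 X_k=\|\phi\one_{\{G>k\}}\|_{L^2(M)}.
\]
By Lemma~\ref{lem:averaging}, $Z_k^2$ is uniformly integrable. By
\eqref{tails}, $\|X_k\|_{L^2_{t,x}}^2\le C/\log k$. Since
$|\sqrt G-1|\le|G-1|$, we have $\langle|\phi|\one_{\{G\le k\}}\rangle\le Z_k$.

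The $L^1(M)$ and $L^2(M)$ norms are equivalent on $\ker\cL$. Hence
$X\le C\langle|\phi|\rangle+C\|\phi^\perp\|_{L^2(M)}$, and \eqref{relax} gives
\[
 X\le C_0(Z_k+X_k+\kappa Q+\kappa XY),
\]
with $C_0$ independent of $k$. Let $O=\{2C_0\kappa Y>1\}$. Outside $O$ we get
$X\le2C_0(Z_k+X_k+\kappa Q)$. On $O$ we use the bound
$X^2\le X_k^2+\sqrt k\,Z_k/\kappa$. Since $|O|\le C\kappa^2$,
\[
 \frac1\kappa\int_OZ_k\le C\Bigl(\int_OZ_k^2\Bigr)^{1/2}\longrightarrow0 .
\]
Thus $X^2$ is bounded by $CZ_k^2$ plus a function whose $L^1$ norm has upper
limit at most $C/\log k$. As $k$ is arbitrary, $X^2$ is uniformly integrable.
So are $Y^2\le\mathsf E_h(X^2)$ and $\Xi$.

By \eqref{relax}, $\|\phi^\perp\|_{L^2(M)}$ tends to zero in measure. It is
bounded by $X$, so it tends to zero in $L^2$. Finally,
$\phi^2\le2(\phi^\perp)^2+CX^2(1+|v|^2)^2$.
\end{proof}

\begin{lemma}\label{lem:bad}
Let $\Sigma=\{|G-1|\ge1/2\}$ and $0\le w\in L^3(M)$. The following functions
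tend to zero in $L^1(dt\,dm)$:
\[
 \kappa^{-1}|\phi|\one_\Sigma\,w,\qquad \kappa^{-2}\one_\Sigma\,w,\qquad
 \bigl(\phi^2\one_{\Sigma^c}-(\Pi\phi)^2\bigr)w,\qquad
 \kappa^{-2}G\one_\Sigma(1+|v|).
\]
\end{lemma}

\begin{proof}
The function $\varpi(t,x)=\|(1+|v|^2)\,w\min(1,\kappa|\phi|)\|_{L^2(M)}$ is
bounded and tends to zero in measure. Hence $\Xi\varpi\to0$ in $L^1$. We have
$\kappa|\phi|\ge1/5$ on $\Sigma$, $\kappa|\phi|\le1$ on $\Sigma^c$, and
$|\Pi\phi|\le CX(1+|v|^2)$. By \eqref{relax},
\[
 \kappa^{-1}\langle|\phi|\one_\Sigma w\rangle
 \le\kappa^{-1}\langle|\phi^\perp|\one_\Sigma w\rangle
 +5\langle|\phi|\,|\Pi\phi|\one_\Sigma w\rangle\le C\Xi\varpi .
\]
This proves the first two claims. For the third, write
\[
 \phi^2\one_{\Sigma^c}-(\Pi\phi)^2
 =\one_{\Sigma^c}\phi\,\phi^\perp+\one_{\Sigma^c}(\Pi\phi)\phi^\perp
 -\one_\Sigma(\Pi\phi)^2 .
\]
The norm of the right-hand side in $L^1(wM)$ is at most
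$C\Xi\varpi+CX\|\phi^\perp\|_{L^2(M)}$, which tends to zero in $L^1_{t,x}$.

For the last claim, the region $\{G>ke^{|v|^2/8}\}$ contributes at most
$C/\sqrt{\log k}$, by \eqref{tails}. On its complement we use the second claim
with $w=k(1+|v|)e^{|v|^2/8}$.
\end{proof}

\subsection{Conservation laws and fluxes}

Let $\beta(y)=\max(-\frac12,\min(y-1,\frac12))$, and define
\[
 g=\kappa^{-1}\beta(G)\one_{\{|v|\le\kappa^{-1/4}\}},\qquad
 \Gamma=\one_{\Sigma^c}\one_{\{|v|\le\kappa^{-1/4}\}},\qquad \gamma=\Pi g .
\]
Since $\beta$ is bounded, the velocity cutoff changes $g$ by less than any
power of $\kappa$ in every polynomially weighted $L^2(M)$ norm. Apart from this
cutoff,
\begin{equation}\label{gphi}
 g-2\phi=\kappa\phi^2\one_{\Sigma^c}+O(|\phi|)\one_\Sigma
 =O\bigl(|\phi|\min(1,\kappa|\phi|)\bigr).
\end{equation}
Lemma~\ref{lem:UI} therefore gives $g-2\phi\to0$ and $\gamma-2\phi\to0$ in
$L^2(dt\,dm)$. By Lemma~\ref{lem:averaging}, the coefficients of $\gamma$ are
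compact in $x$. Equation \eqref{renorm} becomes
\begin{equation}\label{geq}
 (\kappa\partial_t+v\cdot\nabla_x)g
 =\Gamma\int sS\,\chi_hbM_*\,dx_*\,dv_*\,d\omega .
\end{equation}

\begin{lemma}\label{lem:conservation}
Let $\Psi(x,v)=\alpha(x)\eta(v)$ with $\alpha\in C^1(\T^d)$ and
$\eta\in\ker\cL$. Then
\[
 \frac d{dt}\int g\Psi\,dm-\frac1\kappa\int g\,v\cdot\nabla_x\Psi\,dm
 \longrightarrow0\qquad\text{in }L^1(0,T).
\]
\end{lemma}

\begin{proof}
By \eqref{geq}, the expression equals $\kappa^{-1}\int sS\,\Gamma\Psi\,d\mu_h$.
Let $\Gamma_4=\Gamma\Gamma_*\Gamma'\Gamma_*'$. By the symmetries of $s$ and
$S$, this is
\begin{equation}\label{defect}
 -\frac1{4\kappa}\int sS\,\Gamma_4\,\Delta\Psi\,d\mu_h
 +\frac1\kappa\int sS\,(\Gamma-\Gamma_4)\Psi\,d\mu_h .
\end{equation}
Insert $S=2\sqrt{GG_*}+\kappa^2\mathsf e$. Since
$|\Gamma\Psi|\le C\kappa^{-1/2}$, the terms containing $\mathsf e$ are
$O(\kappa^{1/2})$ in $L^1(0,T)$. It remains to treat the terms containing
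$\sqrt{GG_*}$.

Put $\mathsf w=1+|v|^2+|v_*|^2$, which is invariant under collisions. As $\eta$
is a collision invariant,
$|\Delta\Psi|=|\alpha(x)-\alpha(x_*)|\,|\eta'-\eta|\le Ch\mathsf w$. Also
$GG_*\Gamma_4\le C$. The first term of \eqref{defect} thus contributes
$O(h/\kappa)$.

In the second term $G\le3/2$, so its contribution is at most
\[
 C\|s\|_h\Bigl(\kappa^{-2}\int G_*(1+|v|^2)^2(1-\Gamma_4)\,d\mu_h\,dt\Bigr)^{1/2}.
\]
Use $G_*\le(G\one_\Sigma)_*+3/2$. In the part coming from the constant $3/2$,
bound $1+|v|^2$ by $\mathsf w$, and bound $1-\Gamma_4$ by the sum of $1-\Gamma$
over the four velocities. The quantity in parentheses is then at most
\[
 C\kappa^{-2}\int\bigl[G\one_\Sigma(1+|v|)+(1-\Gamma)(1+|v|)^5\bigr]\,dm\,dt .
\]
This tends to zero by Lemma~\ref{lem:bad} and the Gaussian decay of $M$.
\end{proof}

\begin{lemma}\label{lem:flux}
Let $E$ be a component of $A$ or $B$. The flux
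$F_E=\kappa^{-1}\langle Eg\rangle$ is uniformly integrable on
$[0,T]\times\T^d$, and
\[
 F_E-\tfrac12\langle E\gamma^2\rangle\longrightarrow
 \tfrac12\int(r^+_\infty-r^-_\infty)\Delta\widehat E\,d\mu
\]
in the sense of distributions.
\end{lemma}

\begin{proof}
Put $F=\kappa^{-1}\langle E\phi\rangle=\kappa^{-1}\langle E\phi^\perp\rangle$.
Then $|F|\le C\Xi$ by \eqref{relax}. By \eqref{gphi} and Lemma~\ref{lem:bad},
\begin{equation}\label{flux1}
 F_E=2F+\langle E(\Pi\phi)^2\rangle+o(1)
 =2F+\tfrac14\langle E\gamma^2\rangle+o(1)\qquad\text{in }L^1_{t,x}.
\end{equation}
This proves uniform integrability.

Since $\widehat E$ lies in the domain of $\cL$, we have
$b\,\Delta\widehat E\in L^2(MM_*\,dv\,dv_*\,d\omega)$. The bilinear form
$\mathfrak q(\varphi,\psi)=\int\varphi(v)\psi(v_*)\Delta\widehat E\,d\mu$ is
therefore bounded on $L^2(M)$. For $\varphi\in L^2(M)$,
\[
 \int\varphi'\,\Delta\widehat E\,d\mu=-\int\varphi\,\Delta\widehat E\,d\mu
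 =\langle E\varphi\rangle .
\]
If $\varphi\in\ker\cL$, then $(\varphi+\varphi_*)^2$ is invariant under
collisions, hence orthogonal to $\Delta\widehat E$. It follows that
$\mathfrak q(\varphi,\varphi)=\langle E\varphi^2\rangle$ for such $\varphi$.

Multiply \eqref{q} by $\Delta\widehat E$ and integrate against
$\chi_h\,dx_*\,d\mu$. This gives
\[
 2F+2\mathsf E_hF=\int q\,\Delta\widehat E\,\chi_h\,dx_*\,d\mu
 +2\mathfrak q(\phi,\mathsf E_h\phi).
\]
Compactness in $x$ implies $\mathsf E_h\gamma-\gamma\to0$ in $L^2$. Hence the
last term is $\frac12\langle E\gamma^2\rangle+o(1)$ in $L^1_{t,x}$. Since $F$
is bounded in $L^1$, we have $\mathsf E_hF-F\to0$ in distributions. Therefore
$2F-\frac14\langle E\gamma^2\rangle$ converges to
$\frac12\int(r_\infty^+-r_\infty^-)\Delta\widehat E\,d\mu$. Combine this with
\eqref{flux1}.
\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorem~\ref{thm:hydro}]
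\textbf{Step 1: the moments.}
The functions $v_j$, $\xi$ and $|v|^2$ form an orthogonal basis of $\ker\cL$.
Thus
\[
 \gamma=u^\kappa\cdot v+\theta^\kappa\xi+p^\kappa\frac{|v|^2}{d+2},\qquad
 u^\kappa=\langle vg\rangle,\quad
 \theta^\kappa=\frac{\langle\xi g\rangle}{c_p},\quad
 p^\kappa=\frac{\langle|v|^2g\rangle}d .
\]
Put $c_s^2=(d+2)/d$. Lemma~\ref{lem:conservation} gives
\begin{equation}\label{moments}
\begin{gathered}
 \partial_tu^\kappa+\kappa^{-1}\nabla p^\kappa+\dv F_A=o(1),\qquad
 c_p\partial_t\theta^\kappa+\dv F_B=o(1),\\
 \partial_tp^\kappa+\kappa^{-1}c_s^2\dv u^\kappa+\tfrac2d\dv F_B=o(1),
\end{gathered}
\end{equation}
where each spatial Fourier coefficient of the errors tends to zero in
$L^1(0,T)$.

Write $u^\kappa=\mathbf Pu^\kappa+\nabla\Phi^\kappa$ and
$p^\kappa=\bar p^\kappa(t)+\mathring p^\kappa$, where $\Phi^\kappa$ and
$\mathring p^\kappa$ have zero mean. The fluxes are uniformly integrable, so
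each Fourier coefficient of $\mathbf Pu^\kappa$, $\theta^\kappa$ and
$\bar p^\kappa$ is equicontinuous in time. Along a subsequence, all these
coefficients converge uniformly. By compactness in $x$,
\[
 \mathbf Pu^\kappa\to u,\qquad\theta^\kappa\to\theta+\bar\theta,\qquad
 \bar p^\kappa\to\bar p\qquad\text{in }L^2_{t,x}\text{ and in }C([0,T];H^{-3}).
\]
Here $U=(u,\theta)\in L^\infty(0,T;\cH)$, and $\bar\theta$ and $\bar p$ are
constants. Multiplying \eqref{moments} by $\kappa$ shows that
$\nabla\Phi^\kappa$ and $\mathring p^\kappa$ tend weakly to zero in
$L^2_{t,x}$.

\medskip\noindent
\textbf{Step 2: the convection terms.}
Gaussian integration gives
\[
 \tfrac12\langle A\gamma^2\rangle=u^\kappa\otimes u^\kappa
 -\tfrac1d|u^\kappa|^2\,\mathrm{Id},\qquad
 \tfrac12\langle B\gamma^2\rangle=(c_p\theta^\kappa+p^\kappa)u^\kappa .
\]
Products with at least one strongly convergent factor pass to the limit. We
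claim that $\mathbf P\dv(\nabla\Phi^\kappa\otimes\nabla\Phi^\kappa)$ and
$\dv(\mathring p^\kappa\nabla\Phi^\kappa)$ tend to zero in distributions. By
compactness in $x$, it suffices to prove this for $\Phi=P_n\Phi^\kappa$ and
$p=P_n\mathring p^\kappa$ with $n$ fixed. These functions are bounded together
with their spatial derivatives. By \eqref{moments}, both
$\kappa\partial_t\Phi+p$ and $\kappa\partial_tp+c_s^2\Delta_x\Phi$ are
$O(\kappa)$ in $L^1_tC^1_x$. Up to errors $O(\kappa)$ in $L^1$, it follows that
\begin{align*}
 \dv(\nabla\Phi\otimes\nabla\Phi)
 &=\tfrac12\nabla\bigl(|\nabla\Phi|^2-c_s^{-2}p^2\bigr)
 -\kappa c_s^{-2}\partial_t(p\nabla\Phi),\\
 \dv(p\nabla\Phi)&=-\tfrac\kappa2\partial_t\bigl(|\nabla\Phi|^2+c_s^{-2}p^2\bigr).
\end{align*}
This proves the claim. The constants $\bar\theta$ and $\bar p$ do not
contribute, since $\dv u=0$. By \eqref{moments} and Lemma~\ref{lem:flux}, for
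every smooth $W\in\cH$,
\begin{equation}\label{limit1}
 \frac d{dt}(U,W)=\fB(U,W)
 +\tfrac12\int(r^+_\infty-r^-_\infty)\Lambda W\,dx\,d\mu .
\end{equation}

\medskip\noindent
\textbf{Step 3: the dissipative terms.}
The function $\Gamma\sqrt{GG_*}$ tends to $1$ in $dt\,d\mu_h$-measure, and its
square is at most $C(1+(G\one_\Sigma)_*)$. By Lemma~\ref{lem:bad},
$\|\Gamma\sqrt{GG_*}-1\|_h\to0$. We can therefore pass to the limit in
\eqref{geq}, tested against a bounded and compactly supported $\eta(v)$. The
weak limit of $g$ is $g_U$ plus a function of $v$ alone, and
$v\cdot\nabla_xg_U=A:\nabla u+B\cdot\nabla\theta$. With
$s\rightharpoonup s_\infty$, we obtain
\[
 \langle\eta A\rangle:\nabla u+\langle\eta B\rangle\cdot\nabla\theta
 =2\int s_\infty\eta\,d\mu=-\tfrac12\int s_\infty\Delta\eta\,d\mu
 =\tfrac12\int(r_\infty^++r_\infty^-)\Delta\eta\,d\mu
\]
in distributions. By density this holds for all $\eta\in L^2((1+|v|)M)$. Take
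$\eta=\widehat A_{ij}$ and $\eta=\widehat B_j$. By \eqref{iso}, the fields
$\nabla u+\nabla u^{\mathsf T}$ and $\nabla\theta$ lie in $L^2_{t,x}$. Hence
$U\in L^2(0,T;\cH^1)$, and
\begin{equation}\label{limit2}
 \fD(U,W)=\tfrac12\int(r^+_\infty+r^-_\infty)\Lambda W\,dx\,d\mu .
\end{equation}
By \eqref{FD} and the Riesz theorem, the first identity in \eqref{controls}
defines $V\in L^2(0,T;\cH^1)$. Then \eqref{limit2} gives the second identity,
and \eqref{limit1} becomes \eqref{skeleton}.

\medskip\noindent
\textbf{Step 4: the field $U^G$ and the entropy.}
We have $|G-1-\beta(G)|\le(1+G)\one_\Sigma$. At each time,
$m(\Sigma)\le C\kappa^2$. By \eqref{tails} and H\"older's inequality,
\[
 \frac1\kappa\int(1+G)\one_\Sigma(1+|v|^2)\,dm
 \le C\kappa+\frac C\kappa\int_\Sigma e^{|v|^2/8}(1+|v|^2)\,dm\le C\kappa^{1/3}.
\]
Since $\int g_W\,dm=0$, it follows that $(U^G_t,W)-\int g_t\,g_W\,dm\to0$,
uniformly in $t$ and in $W$ in the unit ball of $\cH^3$. Thus
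$\|U^G-U\|_\infty\to0$.

Fix $t$ and let $O=\{|G_t-1|\le\sqrt\kappa\}$. Then $m(O^c)\le C\kappa$, and
$g_t$ is bounded in $L^2(m)$. Hence $(U_t,W)=\lim\int_Og_t\,g_W\,dm$, so that
$\|U_t\|\le\liminf\|g_t\one_O\|_{L^2(m)}$. On $O$ we have
$\ell(G_t)\ge\frac12(1-o(1))\kappa^2g_t^2$. This proves the last assertion.
\end{proof}

\section{Molecular chaos on rare events and the upper bound}\label{sec:upper}

We first associate a kinetic path with any law of finite entropy. We then prove
the decoupling lemma and a time-discretization estimate. These are combined in
Proposition~\ref{prop:structure}, which describes an arbitrary event of
probability at least $e^{-Ca_N}$.

\subsection{The mean density and the mean flux}

Let $\Omega_N^0$ be the event $\{\sum_i|v_i|^2\le2dN\}$. On it, the total
collision rate is at most $CN\kappa^{-2}h^{-d}$. Let $P$ be a law on
trajectories with $P(\Omega_N^0)=1$ and $H(P|\PP_N)<\infty$. It need not be
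Markov or exchangeable. Define $G_t$, $K_t$ and a symmetric function $J$ by
\[
 G_t\,m=\frac1N\sum_i\mathrm{Law}_P(z_i(t)),\qquad
 K_t\,m\otimes m=\frac1{N^2}\sum_{i\ne j}\mathrm{Law}_P(z_i(t),z_j(t)),
\]
and by the first of the identities
\begin{equation}\label{meanflux}
 \E_P\,\cN(F)=\frac N{2\kappa^2}\int FJ\,d\mu_h\,dt,\qquad
 \E_P\,\cN^0(F)=\frac N{2\kappa^2}\int FK\,d\mu_h\,dt,
\end{equation}
for symmetric $F\ge0$. These densities exist because $P\ll\PP_N$. The second
identity follows from the definition of $K$.

\begin{lemma}\label{lem:entropy}
The pair $(G,J)$ is a kinetic path, and
$\E_P\,\cN(1)\le H(P|\PP_N)+CN\kappa^{-2}h^{-d}$. For every $t\in[0,T]$,
\begin{equation}\label{entropy}
 \frac{H(P|\PP_N)}{a_N}\ge\frac1{\kappa^2}\int\ell(G_t)\,dm
 +\frac1{2\kappa^4}\int_0^t\!\!\int\widetilde K\,\ell(J/\widetilde K)\,d\mu_h\,dt'
 +\frac1{2\kappa^4}\int_t^T\!\!\int K\,\ell(J/K)\,d\mu_h\,dt'.
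\end{equation}
Here $0\,\ell(J/0)$ is $0$ if $J=0$ and $+\infty$ otherwise.
\end{lemma}

\begin{proof}
Under $\PP_N$, the past and the future are independent given the state at time
$t$. The past, read backward, is the same process with the direction of
transport reversed. Indeed, each collision is an involution that preserves
$m^{\otimes N}$ and the rate \eqref{rate}. In the reversed process, incoming
and outgoing velocities are exchanged.

Let $\varphi$ and $F$ be bounded, with $F$ symmetric. The exponential
supermartingales of the forward and backward processes give
\[
 \E_{\PP_N}\exp\Bigl\{\sum_i\varphi(z_i(t))+\cN(F)
 -\cN^0\bigl(\one_{[0,t]}(e^{\widetilde F}-1)+\one_{(t,T]}(e^F-1)\bigr)\Bigr\}
 \le\Bigl(\int e^\varphi dm\Bigr)^N.
\]
The entropy inequality with $t=0$, $\varphi=0$ and $F=1$ gives the bound on
$\E_P\,\cN(1)$. In particular, $J$ is integrable. For general $t$, $\varphi$
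and $F$, it gives
\[
 H(P|\PP_N)\ge N\int\bigl(\varphi G_t-e^\varphi+1\bigr)dm
 +\frac N{2\kappa^2}\int\bigl(FJ-K^{(t)}(e^F-1)\bigr)\,d\mu_h\,dt',
\]
where $K^{(t)}=\widetilde K\one_{[0,t]}+K\one_{(t,T]}$. Let $\varphi$ and $F$ be
truncations of $\log G_t$ and $\log(J/K^{(t)})$. Monotone convergence yields
\eqref{entropy}.

Finally, for bounded measurable $\varphi$, the quantity
$\sum_i\varphi(x_i(t)-tv_i(t)/\kappa,v_i(t))$ changes only at collisions.
Taking expectations and using \eqref{meanflux} gives \eqref{balance} in
integrated form.
\end{proof}

\subsection{A decoupling lemma}

We write $\mathsf I(\cdot\,;\cdot)$ for mutual information.

\begin{lemma}\label{lem:decoupling}
Let $\PP$ be a probability measure on a standard Borel space. For $0\le l<L$,
let $(Z^l_1,\dots,Z^l_N)$ be a random vector with law $m^{\otimes N}$ under
$\PP$. Let $\PP(\cA)>0$ and $0<\epsilon<1$. Then there is a probability measure
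$P$ with $P(\cA)=1$ such that
\[
 H(P|\PP)\le\frac{1-\log\PP(\cA)}{1-\epsilon},\qquad
 \sum_{i<j}\mathsf I_P(Z_i^l;Z_j^l)\le\frac L\epsilon\bigl(H(P|\PP)+1\bigr)
 \quad\text{for every }l.
\]
\end{lemma}

\begin{proof}
For laws $P$ with $P(\cA)=1$ and finite entropy, put
\[
 \mathscr F(P)=H(P|\PP)-\frac\epsilon L\sum_{l,i}H(\mathrm{Law}_P(Z_i^l)\,|\,m).
\]
Entropy relative to a product measure is superadditive. Hence
$(1-\epsilon)H(P|\PP)\le\mathscr F(P)\le H(P|\PP)$. Choose $P$ with
$\mathscr F(P)\le\inf\mathscr F+1/N$. Comparison with $\PP(\,\cdot\,|\cA)$
proves the first bound.

Fix $l$, and write $Z_i=Z_i^l$ and $Z_{<j}=(Z_1,\dots,Z_{j-1})$. By the chain
rule,
\begin{equation}\label{chain}
 \sum_j\mathsf I_P(Z_j;Z_{<j})
 =H(\mathrm{Law}_P(Z)\,|\,m^{\otimes N})-\sum_iH(\mathrm{Law}_P(Z_i)\,|\,m)
 \le H(P|\PP).
\end{equation}
Now fix $j\ge2$. Draw a sample point $\mathbf z$ from $P$. Then draw a new
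variable $\widehat Z$ from the conditional law of $Z_j$ given $Z_{<j}$,
evaluated at $Z_{<j}(\mathbf z)$. The pair $(\widehat Z,Z_{<j})$ has the same
law as $(Z_j,Z_{<j})$. Therefore
\[
 \mathsf I(\widehat Z;\mathbf z)=\mathsf I_P(Z_j;Z_{<j})<\infty,\qquad
 \mathsf I(\widehat Z;Z_i)=\mathsf I_P(Z_j;Z_i)\quad\text{for }i<j .
\]
Let $P^{\widehat Z}$ be the conditional law of $\mathbf z$ given $\widehat Z$.
On average, conditioning on $\widehat Z$ increases the relative entropy of any
function of $\mathbf z$ by its mutual information with $\widehat Z$. In
particular, $P^{\widehat Z}$ is almost surely admissible, and
\[
 \mathscr F(P)-\frac1N\le\E\,\mathscr F(P^{\widehat Z})
 =\mathscr F(P)+\mathsf I(\widehat Z;\mathbf z)
 -\frac\epsilon L\sum_{l',i}\mathsf I(\widehat Z;Z_i^{l'}).
\]
Keeping only the terms with $l'=l$ and $i<j$, we obtain
\[
 \frac\epsilon L\sum_{i<j}\mathsf I_P(Z_i;Z_j)
 \le\mathsf I_P(Z_j;Z_{<j})+\frac1N .
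\]
Sum over $j$ and use \eqref{chain}.
\end{proof}

\subsection{The structure of rare events}

By \eqref{scaling}, we can choose $\epsilon=\epsilon_N\to0$ with
$\epsilon^2N\kappa^{16}h^{5d}\to\infty$. Put
$L=\lceil\epsilon^{-1}\kappa^{-10}h^{-3d}\rceil$, $\tau=T/L$ and $t_l=l\tau$.
Then
\begin{equation}\label{grid}
 \frac\tau{\kappa^2h^d}+\frac{L\kappa^2}{\epsilon N}+\frac1N=o(\kappa^8h^{2d}),
 \qquad L\kappa^{-d}\log(1/\kappa)=o(a_N).
\end{equation}

\begin{lemma}\label{lem:osc}
There are events $\Omega_N^1\subset\Omega_N^0$ with
$a_N^{-1}\log\PP_N((\Omega_N^1)^c)\to-\infty$, on which
\[
 \max_{l<L}\ \sup_{t\in[t_l,t_{l+1}]}\|U_t^N-U^N_{t_l}\|_{\cH^{-3}}
 \le C\kappa^{1/4}.
\]
\end{lemma}

\begin{proof}
Let $n=\lceil N\kappa^{3/2}\rceil$. Then $n/a_N\to\infty$ and $\log L=o(n)$, so
we may discard $O(L)$ events of probability at most $e^{-n}$. For large $N$,
the complement of $\Omega_N^0$ is such an event.

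On $\Omega_N^0$, the number of collisions in $[t_l,t_{l+1}]$ is dominated by a
Poisson variable of mean $o(N\kappa^8)$. We may thus assume that it is at most
$n$. Under $m^{\otimes N}$, the probability that some $3n$ particles satisfy
$\sum|v_i|^2>N\kappa^{5/4}$ is at most
\[
 \binom N{3n}2^{3nd/2}e^{-N\kappa^{5/4}/4}\le e^{-n}.
\]
We may thus assume that this happens at no time $t_l$.

Call a particle exceptional if it collides during $[t_l,t_{l+1}]$ or has speed
above $1/\kappa$ at time $t_l$. There are at most $2n+2dN\kappa^2\le3n$ such
particles, and their total energy is constant on the interval. If
$\|W\|_{\cH^3}\le1$, then $|g_W|+|\nabla_xg_W|\le C(1+|v|^2)$. The exceptional
particles therefore contribute $O(\kappa^{1/4})$ to $(U_t^N,W)$. Each other
particle moves by at most $\tau\kappa^{-2}$, so their total contribution varies
by $O(\tau\kappa^{-3})$.
\end{proof}

\begin{proposition}\label{prop:structure}
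Let $0\le a<\infty$, and let $\cA_N$ be events with
$\PP_N(\cA_N)\ge e^{-(a+o(1))a_N}$ along a subsequence. Then there are laws
$P_N$, concentrated on $\cA_N\cap\Omega_N^0$, such that
\begin{equation}\label{chaos}
 H(P_N|\PP_N)\le(a+o(1))a_N,\qquad
 \bigl\|\sqrt K-\sqrt{GG_*}\bigr\|_h=o(\kappa^2).
\end{equation}
The associated kinetic paths satisfy \eqref{hyp}. Let $(U,r^\pm_\infty)$ be a
limit given by Theorem~\ref{thm:hydro}. Along the corresponding subsequence,
the $P_N$-essential supremum of $\|U^N-U\|_\infty$ tends to zero. For every
$t$,
\begin{equation}\label{cost}
 \tfrac12\|U_t\|^2+\int_0^t\!\!\int(r^-_\infty)^2\,dx\,d\mu\,dt'
 +\int_t^T\!\!\int(r^+_\infty)^2\,dx\,d\mu\,dt'\le a.
\end{equation}
In particular, $\cI(U)\le a$.
\end{proposition}

\begin{proof}
\textbf{Step 1: fixing the hydrodynamic path.}
By Lemma~\ref{lem:osc}, we may assume that $\cA_N\subset\Omega_N^1$. Expand
$U^N_{t_l}$ in the trigonometric orthonormal basis of $\cH$. On $\Omega_N^0$,
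each coefficient is $O(1/\kappa)$. The frequencies above $1/\kappa$ thus
contribute $O(\kappa^{1/2})$ in $\cH^{-3}$. Round all other coefficients to
multiples of $\kappa$, at all times $t_l$. By \eqref{grid}, there are
$e^{o(a_N)}$ possible outcomes. Restrict $\cA_N$ to the most likely one. The
lower bound on $\PP_N(\cA_N)$ is preserved, and any two trajectories in $\cA_N$
now have fields within $C\kappa^{1/4}$ of each other in $\|\cdot\|_\infty$.

Apply Lemma~\ref{lem:decoupling} to $\cA_N$ with $Z^l_i=z_i(t_l)$, and call the
resulting law $P_N$. It satisfies the entropy bound in \eqref{chaos}. Since
$U^G=\E_{P_N}U^N$, we have $\|U^N-U^G\|_\infty\le C\kappa^{1/4}$ almost surely
under $P_N$.

\medskip\noindent
\textbf{Step 2: chaos.}
Let $\mathsf d_t=\|\sqrt{K_t}-\sqrt{G_t\otimes G_t}\|_{L^2(m\otimes m)}$. The
squared Hellinger distance is subadditive under sums of measures. It is bounded
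by the total variation distance and, for probability measures, by the relative
entropy. Lemma~\ref{lem:decoupling} therefore gives
\[
 \mathsf d_{t_l}^2\le\frac2{N^2}\sum_{i<j}\mathsf I_{P_N}(Z_i^l;Z_j^l)+\frac1N
 \le\frac{CL\kappa^2}{\epsilon N}+\frac1N .
\]
Let $f_l$ be the expected fraction of particles that collide in
$(t_l,t_{l+1}]$. For $t$ in this interval, $K_t$ and $G_t\otimes G_t$ differ by
at most $Cf_l$ in $L^1$ from the free transports of their values at $t_l$. Free
transport preserves the Hellinger distance, so
$\mathsf d_t^2\le C(\mathsf d_{t_l}^2+f_l)$. Lemma~\ref{lem:entropy} gives
$\sum_lf_l\le C\kappa^{-2}h^{-d}$. By \eqref{grid}, we conclude that
$\int_0^T\mathsf d_t^2\,dt=o(\kappa^8h^{2d})$.

We have $\chi_hb\le h^{-d}(|v|+|v_*|)$, and the second moments of $K_t$ and
$G_t$ are bounded. The Cauchy--Schwarz inequality gives
\[
 \bigl\|\sqrt K-\sqrt{GG_*}\bigr\|_h^2\le Ch^{-d}\int_0^T\mathsf d_t\,dt
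 =o(\kappa^4).
\]
This completes the proof of \eqref{chaos}.

\medskip\noindent
\textbf{Step 3: the cost.}
Put $\rho^+=\kappa^{-2}(J^{1/2}-K^{1/2})$ and
$\rho^-=\kappa^{-2}(J^{1/2}-\widetilde K^{1/2})$. By \eqref{chaos},
$\|\rho^\pm-r^\pm\|_h\to0$. Since $K\ell(J/K)\ge\kappa^4(\rho^+)^2$, and
likewise for $\rho^-$, inequality \eqref{entropy} implies \eqref{hyp}. Thus
Theorem~\ref{thm:hydro} applies, and Step~1 gives the convergence of $U^N$.

On the set $\{K\ge1/2,\ |\rho^+|\le1/\kappa\}$, Taylor's formula gives
\[
 K\ell(J/K)=2\kappa^4(\rho^+)^2(1+O(\kappa)).
\]
The complement of this set has vanishing $dt\,d\mu_h$-measure. Restricting
$\rho^+$ to the set therefore does not change its weak limit $r^+_\infty$. The
same argument applies to $\rho^-$ and $\widetilde K$. Weak lower semicontinuity
in \eqref{entropy} now proves \eqref{cost}.

By \eqref{controls} and \eqref{FD}, we have
$\fD(V)\le\int(r_\infty^+)^2dx\,d\mu$ and
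$\fD(U-V)\le\int(r_\infty^-)^2dx\,d\mu$. Hence \eqref{twosided} gives
$\cI(U)\le a$.
\end{proof}

\begin{corollary}\label{cor:UB}
The bound \eqref{UB} holds for $\PP_N$ and $\cI$.
\end{corollary}

\begin{proof}
Suppose that the left-hand side equals $-a>-\infty$. Apply
Proposition~\ref{prop:structure} to $\cA_N=\{U^N\in\mathcal F\}$. The resulting
path $U$ is a uniform limit of elements of $\mathcal F$. Hence
$U\in\mathcal F$, and $\cI(U)\le a$.
\end{proof}

\section{The lower bound}\label{sec:lower}

We tilt the collision rates only in cells of moderate density, since the number
of collisions in dense cells is not controlled. Two lemmas identify the
compensator and the mean of the corresponding collision martingale. We then
prove the lower bound near smooth paths and pass to general initial profiles.

\subsection{The collision martingale}

Let $\Theta_t(x)=1$ if the cell of $x$ contains at most $2Nh^d$ particles at
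time $t$, and let $\Theta_t(x)=0$ otherwise. This process is predictable. Let
$F(t,x,v,v_*,\omega)$ be continuous, compactly supported and symmetric in
$(v,v_*)$. We write $F_h$ for $F$ with $x$ replaced by the center of its cell.

\begin{lemma}\label{lem:static}
The random variable $2\kappa^2N^{-1}\cN^0(\Theta F_h)$ is bounded by a
constant. If $H(P_N|\PP_N)=o(N)$, it converges in $P_N$-probability to
$\int F\,dx\,d\mu\,dt$.
\end{lemma}

\begin{proof}
With $\psi=\int Fb\,d\omega$, the variable equals
\[
 \int_0^T\frac1{N^2}\sum_{i\ne j}\chi_h(x_i,x_j)\,\Theta_t(x_i)\,
 \psi_h(t,x_i,v_i,v_j)\,dt .
\]
It is bounded by $2T\|\psi\|_{L^\infty}$. By uniform approximation, we may
assume that $\psi$ is constant in $v$ and in $v_*$ on the sets of a fixed
finite partition $(O_k)$ of $\R^d$. Let
$\delta_t=\sum_{D,k}|(\pi_t^N-m)(D\times O_k)|$, where $D$ runs over the cells.
A cell with $\Theta=0$ contributes at least $h^d$ to $\delta_t$. Comparing cell
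by cell, the integrand therefore differs from
$\int\psi_hMM_*\,dx\,dv\,dv_*$ by at most $C\delta_t+C/(Nh^d)$.

Hoeffding's inequality and a union bound over signs give
$\PP_N(\delta_t>\delta)\le2^{Ch^{-d}}e^{-N\delta^2/2}$. Since $h^{-d}=o(N)$,
the entropy inequality shows that $\delta_t\to0$ in $P_N$-probability for each
$t$. Dominated convergence finishes the proof.
\end{proof}

\begin{lemma}\label{lem:martingale}
For the laws and the limit in Proposition~\ref{prop:structure},
\[
 \frac1N\,\E_{P_N}(\cN-\cN^0)(\Theta F_h)\longrightarrow
 \int Fr^+_\infty\,dx\,d\mu\,dt .
\]
\end{lemma}

\begin{proof}
Define $J_1$ and $K_1$ as in \eqref{meanflux}, with the factor $\Theta$
inserted in $\cN$ and $\cN^0$. Put $J_2=J-J_1$, $K_2=K-K_1$ and
$\rho_i=\kappa^{-2}(\sqrt{J_i}-\sqrt{K_i})$. Repeat the proof of
Lemma~\ref{lem:entropy} with $t=0$, multiplying the test function by $\Theta$
or by $1-\Theta$. This shows that $\|\rho_1\|_h$ and $\|\rho_2\|_h$ are bounded.

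We claim that $K_1-1\to0$ in $L^1(dt\,d\mu_h)$ on bounded velocity sets. Where
$\Theta=1$, a particle has at most $2Nh^d$ possible partners. On a bounded
velocity set, the integral of $K_1\one_{\{G>2\}}$ is therefore at most
$C\int G\one_{\{G>2\}}\,dm\,dt$, which tends to zero. The same holds with $G_*$
in place of $G$. On $\{G\le2,\ G_*\le2\}$ we use $K_1\le K$ and \eqref{chaos}.
It follows that $(K_1-1)_+\to0$ in $L^1$ on bounded velocity sets. By
Lemma~\ref{lem:static}, the integral of $K_1-1$ against a continuous velocity
cutoff tends to zero. Hence the negative part tends to zero as well, which
proves the claim.

In particular, $K_2\to0$ in measure. We have
$\kappa^{-2}(J_i-K_i)=2\rho_i\sqrt{K_i}+\kappa^2\rho_i^2$, and the same
identity holds for $(J,K,\rho^+)$. Adding the identities for $i=1,2$ shows that
$\rho^+-\rho_1\to0$ in measure. Both sequences are bounded in $L^2$, so
$\rho_1\rightharpoonup r^+_\infty$. The expression in the statement equals
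$\int F_h(\rho_1\sqrt{K_1}+\frac12\kappa^2\rho_1^2)\,d\mu_h\,dt$, and the
conclusion follows.
\end{proof}

\subsection{Smooth paths}

Let $W_N\to W$ in $\cH$ with $\kappa\|W_N\|_{L^\infty}\to0$. Since
$\int g_{W_N}\,dm=0$, Taylor's formula gives
\begin{equation}\label{partition}
 N\log\int\exp(\kappa g_{W_N})\,dm=a_N\bigl(\tfrac12\|W\|^2+o(1)\bigr).
\end{equation}

\begin{proposition}\label{prop:LB}
For every smooth controlled path $\bar U$ and every $\varrho>0$,
\[
 \liminf_{N\to\infty}a_N^{-1}\log\PP_N\bigl(\|U^N-\bar U\|_\infty<\varrho\bigr)
 \ge-\cI(\bar U).
\]
\end{proposition}

\begin{proof}
Let $\bar V$ be the control of $\bar U$, and put $\bar r=\frac12\Lambda\bar V$.
By \eqref{FD}, $\|\bar r\|_{\mathbb L}^2=\int_0^T\fD(\bar V)\,dt$. Given
$0<\delta<1$, choose $F$ as above with $\|F-\bar r\|_{\mathbb L}\le\delta$. Set
\[
 a=\tfrac12\|\bar U_0\|^2+\|F\|_{\mathbb L}^2,\qquad
 \mathcal Y_N=(U_0^N,\bar U_0)+\frac2N(\cN-\cN^0)(\Theta F_h).
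\]
Then $|a-\cI(\bar U)|\le C_{\bar U}\delta$.

\medskip\noindent
\textbf{Step 1: the tilted gas.}
Let $\QQ_N$ be the law under which the particles are initially independent with
law proportional to $\exp(\kappa g_{\bar U_0})\,dm$, and the collision rates
are multiplied by $\exp(2\kappa^2\Theta F_h)$. Put
$\mathcal V_N=2\kappa^2N^{-1}\cN^0(\Theta F_h^2)$, which is bounded by
Lemma~\ref{lem:static}. Girsanov's formula and \eqref{partition} give
\[
 a_N^{-1}\log\frac{d\QQ_N}{d\PP_N}
 =\mathcal Y_N-\tfrac12\|\bar U_0\|^2-\mathcal V_N+o(1).
\]
Compensating $\cN$ under $\QQ_N$ gives
\[
 \mathcal Y_N=\|\bar U_0\|^2+2\mathcal V_N+\mathcal M_N+o(1),
\]
where $\mathcal M_N$ is centered under $\QQ_N$ and has variance $O(1/a_N)$. In
both formulas the error $o(1)$ is uniform over trajectories. Hence
$H(\QQ_N|\PP_N)=O(a_N)=o(N)$, and Lemma~\ref{lem:static} gives
$\mathcal V_N\to\|F\|^2_{\mathbb L}$ in $\QQ_N$-probability. There are thus
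events $\mathcal G_N$ with $\QQ_N(\mathcal G_N)\to1$ on which
\begin{equation}\label{typical}
 \mathcal Y_N=2a+o(1),\qquad \frac{d\QQ_N}{d\PP_N}=e^{(a+o(1))a_N}.
\end{equation}

\medskip\noindent
\textbf{Step 2: identification of its limit.}
Let $\cA_N=\mathcal G_N\cap\{\|U^N-\bar U\|_\infty\ge\varrho\}$. We claim that
$\QQ_N(\cA_N)\to0$ if $\delta$ is small. Otherwise \eqref{typical} gives
$\PP_N(\cA_N)\ge e^{-(a+o(1))a_N}$ along a subsequence, and
Proposition~\ref{prop:structure} applies. The resulting path satisfies
$\|U-\bar U\|_\infty\ge\varrho$ and $\cI(U)\le a$.

Take the $P_N$-expectation of $\mathcal Y_N$, and use \eqref{typical} and
Lemma~\ref{lem:martingale}. Together with \eqref{cost} at $t=0$, this gives
\[
 (U_0,\bar U_0)+2\int Fr_\infty^+\,dx\,d\mu\,dt=2a,\qquad
 \tfrac12\|U_0\|^2+\|r^+_\infty\|_{\mathbb L}^2\le a .
\]
Therefore
$\frac12\|U_0-\bar U_0\|^2+\|r_\infty^+-F\|_{\mathbb L}^2\le a+a-2a=0$. Thus
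$U_0=\bar U_0$ and $r^+_\infty=F$. By \eqref{controls} and \eqref{FD},
$\int_0^T\fD(V-\bar V)\,dt\le\delta^2$. Consequently,
\[
 \sup_t\cE_t(U)\le a-\tfrac12\|\bar U_0\|^2-\int_0^T\fD(V)\,dt
 \le C_{\bar U}\delta .
\]
Lemma~\ref{lem:stable} now gives $\|U-\bar U\|_\infty^2\le C_{\bar U}\delta$.
For small $\delta$ this is a contradiction, and the claim follows.

By the claim and \eqref{typical},
$\PP_N(\|U^N-\bar U\|_\infty<\varrho)\ge e^{-(a+o(1))a_N}$. Let $\delta\to0$.
\end{proof}

\subsection{General initial profiles}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The assertions about the rate function and about $d=2$ are
Lemmas~\ref{lem:good} and~\ref{lem:dense}. For $\PP_N$ and $\cI$, the upper
bound is Corollary~\ref{cor:UB}. The lower bound follows from
Proposition~\ref{prop:LB} and Lemma~\ref{lem:dense}.

Next let $W\in\cH^3$, and let $\PP_N^W$ be the law with initial profile $W$. By
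\eqref{partition},
\[
 \frac{d\PP_N^W}{d\PP_N}
 =\exp\Bigl\{a_N\bigl[(U_0^N,W)-\tfrac12\|W\|^2+o(1)\bigr]\Bigr\}.
\]
The map $U\mapsto(U_0,W)$ is continuous on $\mathscr X$. The lower bound with
rate $\cI^W$ follows by restricting to small neighborhoods. For the upper
bound, \eqref{partition} and Chebyshev's inequality give
$\PP_N^W(|(U^N_0,W)|>k)\le e^{-(k-C)a_N}$. Cover
$\mathcal F\cap\{|(U_0,W)|\le k\}$ by finitely many closed subsets on which
$(U_0,W)$ varies by at most $1/k$. Apply Corollary~\ref{cor:UB} to each of
them, and let $k\to\infty$.

Finally, let $U^{\rm in}\in\cH$, and choose $W\in\cH^3$ with
$\|W-U^{\rm in}\|\le\delta$. For $n>1$, \eqref{partition} gives
\[
 \E_{\PP_N^W}\Bigl(\frac{d\PP_N^{\rm in}}{d\PP_N^W}\Bigr)^n
 =\exp\Bigl\{a_N\Bigl[\frac{n(n-1)}2\|W-U^{\rm in}\|^2+o(1)\Bigr]\Bigr\}.
\]
By H\"older's inequality, every event $\cA$ satisfies
\[
 \PP_N^{\rm in}(\cA)\le\PP_N^W(\cA)^{1-1/n}\,e^{(n\delta^2+o(1))a_N},
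\]
and the same holds with the two laws exchanged. On controlled paths,
$|(\cI^W)^{1/2}-(\cI^{U^{\rm in}})^{1/2}|\le\delta$. Letting $\delta\to0$ and
then $n\to\infty$ proves \eqref{UB} and \eqref{LB}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:leray}]
We have $\cI^{U^{\rm in}}(U)=0$ if and only if $U$ is controlled,
$U_0=U^{\rm in}$, $V=0$ and $\cE_t(U)\le0$ for all $t$. By
Lemma~\ref{lem:theta}, the temperature does not contribute to $\cE_t$. The
zeros of the rate function are therefore exactly the Leray solutions. Since its
sublevel sets are compact, its infimum over the closed set $\mathcal O^c$ is
positive. Apply \eqref{UB}.
\end{proof}

\appendix

\section{Coercivity for collisions between two positions}\label{app}

Colliding particles occupy different positions. The relaxation estimate
\eqref{relax} therefore needs the following two-species form of the classical
spectral gap.

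\begin{lemma}\label{lem:coercive}
Let $d\mu^\flat=\min(b,1)MM_*\,dv\,dv_*\,d\omega$. There is a constant $C$ such
that, for all $\varphi,\psi\in L^2(M)$,
\[
 \|\varphi-\Pi\varphi\|_{L^2(M)}^2\le
 C\int\bigl(\varphi(v')+\psi(v_*')-\varphi(v)-\psi(v_*)\bigr)^2d\mu^\flat .
\]
\end{lemma}

\begin{proof}
Expand the square and use the symmetries of $\mu^\flat$. The integral equals
$2\langle\nu^\flat(\varphi^2+\psi^2)\rangle$ plus cross terms, where
$\nu^\flat=\int\min(b,1)M_*\,dv_*\,d\omega$ is bounded below by a positive
constant. Each cross term is a value of one of the bilinear forms
\[
 \int f_1(v)f_2(v_*)\,d\mu^\flat,\qquad \int f_1(v)f_2(v')\,d\mu^\flat,\qquad
 \int f_1(v)f_2(v_*')\,d\mu^\flat .
\]
We show that the associated operators on $L^2(M)$ are compact. By the theorem
of Dodds and Fremlin \cite{DF79}, a positivity-preserving operator on $L^2$ is
compact if it is dominated by a compact one. We may therefore replace
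$\min(b,1)$ by $1$. The first operator then has rank one.

The other two become $\int\mathcal T_\omega\,d\omega$, where
$\mathcal T_\omega$ is the conditional expectation given $\mathsf p_\omega v$.
Here $\mathsf p_\omega=\mathrm{Id}-\omega\otimes\omega$ for the second form and
$\mathsf p_\omega=\omega\otimes\omega$ for the third. These operators are
self-adjoint and preserve the finite-dimensional space of Hermite polynomials
of degree $n$. On that space $\mathcal T_\omega$ acts as
$\mathsf p_\omega^{\otimes n}$. The norm of
$(\int\mathcal T_\omega\,d\omega)^d$ there is thus at most
\[
 \int\|\mathsf p_{\omega_1}\cdots\mathsf p_{\omega_d}\|^n\,
 d\omega_1\cdots d\omega_d .
\]
The product has norm less than one when $\omega_1,\dots,\omega_d$ are linearly
independent. The bound therefore tends to zero as $n\to\infty$, which proves
compactness.

Our nonnegative quadratic form on $L^2(M)\times L^2(M)$ is thus a compact
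perturbation of a coercive form. Hence it is coercive on the orthogonal
complement of its kernel. It remains to show that $\varphi\in\ker\cL$ whenever
$(\varphi,\psi)$ lies in this kernel. Exchanging $v$ and $v_*$ and adding shows
that $\varphi+\psi$ is a collision invariant, so $\varphi+\psi\in\ker\cL$.
Subtracting shows that $f(v)-f(v_*)$ is invariant under collisions, where
$f=\varphi-\psi$. It is therefore almost everywhere a function of $v+v_*$ and
$|v-v_*|$. Since it is odd under the exchange of $v$ and $v_*$, it vanishes.
Thus $f$ is constant, and $\varphi\in\ker\cL$.
\end{proof}

\end{document}
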